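\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Log pluricanonical representations and correspondences]
{Log pluricanonical representations and algebraic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{say}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the correspondences of bounded degree between two projective
sub log canonical pairs induce only finitely many linear maps between their
spaces of log pluricanonical forms. With no bound on the degree, there are
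finitely many such maps up to multiplication by rational functions. The
case of birational self-maps is the theorem of Fujino and Gongyo, without
semi-ampleness. We give applications to dominant maps onto varieties which
need not be of general type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our main theorem extends the finiteness of log pluricanonical
representations from the birational self-maps of one pair to the
correspondences between two pairs. We write
$$
R_m(X,\Delta)=H^0(X,\mathcal O_X(\lfloor m(K_X+\Delta)\rfloor))
$$
and view this as a space of rational $m$-canonical forms.

\begin{thm}[{cf.~\cite[Theorem 1.1]{FG}}]\label{main}
Let $(X,\Delta)$ and $(Y,\Gamma)$ be projective sub log canonical pairs of
the same dimension, and let $m$ be a positive integer. Let $\mathcal C_d$
be the set of linear maps
$$
\ell\colon R_m(Y,\Gamma)\to R_m(X,\Delta)
$$
for which there are a variety $Z$ and dominant generically finite maps
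$p\colon Z\dashrightarrow X$ and $q\colon Z\dashrightarrow Y$, of degree at
most $d$, with $q^*\eta=p^*\ell(\eta)$ for every $\eta$.
\begin{itemize}
\item[(i)] The set $\mathcal C_d$ is finite for every $d$.
\item[(ii)] There are finitely many $\ell_j\in\bigcup_d\mathcal C_d$ such
that every member of $\bigcup_d\mathcal C_d$ equals $\varphi\,\ell_j$ for
some $j$ and some $\varphi\in\C(X)^*$.
\end{itemize}
\end{thm}

No positivity is required of the log canonical divisors. The boundaries
need not be effective, the two Kodaira dimensions may differ, and the
correspondences need not be crepant. On the other hand, we cannot drop log
canonicity, nor the bound on either degree in (i), nor take $\varphi$
constant in (ii) (see Example \ref{sharp}).

When the two pairs coincide, we obtain the following statement.

\begin{cor}\label{cor-group}
Let $(X,\Delta)$ be a projective sub log canonical pair. The birational
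self-maps of $X$ which preserve $R_m(X,\Delta)$ act on it through a finite
group. In particular, the image $\rho_m(\Bir(X,\Delta))$ of the group of
$B$-birational, that is, crepant birational, self-maps is finite. Moreover,
the automorphisms of $R_m(X,\Delta)$ induced by correspondences of
arbitrary degree are finite in number modulo scalars.
\end{cor}

The finiteness of pluricanonical representations is due to Nakamura--Ueno
and Deligne (see \cite[Theorem 14.10]{U}). Fujino and Gongyo \cite{FG}
proved it for log canonical pairs with $K_X+\Delta$ semi-ample or big, and
for sub kawamata log terminal pairs; see also \cite{HX}. Fujino and Xu
\cite{FX} replaced semi-ampleness by the existence of a good minimal model,
and good minimal models have now been announced in every dimension
(\cite{OAI}). Granting this, the finiteness of $\rho_m(\Bir(X,\Delta))$ for
log canonical pairs is already known. For Calabi--Yau pairs there are also
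uniform bounds (\cite[Corollary 1.5]{HLS}). These results concern a group
acting on one pair. The new content of Theorem \ref{main} lies in the cases
where there is no such group, and its proof does not use the minimal model
program.

Part (i) comes from a statement about one form at a time (Theorem
\ref{bounded}). It says, for instance, that the orbit of a logarithmic
pluricanonical form under the whole group $\Bir(X)$ meets each
finite-dimensional space in a finite set. It has geometric content even for
targets of Kodaira dimension zero.

\begin{cor}\label{cor-ram}
Let $U$ and $U'$ be smooth quasi-projective varieties of the same dimension
with $\overline\kappa(U')\geq0$. For every $d$, the dominant morphisms
$U\to U'$ of degree at most $d$ have only finitely many ramification
divisors. If $U'$ is projective, the same holds for dominant rational maps.
\end{cor}

Part (ii) gives a version of the Kobayashi--Ochiai theorem in every Kodaira
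dimension.

\begin{cor}\label{cor-ko}
Let $U$ be a smooth variety of any dimension. Let $(Y,\Gamma)$ be a
projective sub log canonical pair with $R_m(Y,\Gamma)\ne0$, and let
$\Phi_m$ be the rational map defined by this space. Let
$f\colon U\dashrightarrow Y$ range over the dominant rational maps such
that $f^*\eta$ is regular on $U$ for every $\eta\in R_m(Y,\Gamma)$. Then
there are only finitely many compositions $\Phi_m\circ f$.
\end{cor}

The condition on $f$ is automatic when $Y$ is smooth and $\Gamma=0$.
Finiteness for targets of general type was proved in \cite{KO}, and in the
logarithmic and orbifold settings in \cite{T} and \cite{BJ}; see
\cite{BJR} for varying targets. For a single dominant self-map of a
projective manifold, the induced map on the base of the Iitaka fibration
has finite order by \cite[Theorem A]{NZ}.

Let us describe the proofs. As in \cite{U} and \cite{FG}, we extract an
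$m$-th root of a pluricanonical form. For $m=1$ and holomorphic forms,
part (i) is a classical lattice argument (cf.~\cite{NP}). For $m>1$ the
cyclic cover moves with the form, and we use the theorem of
Cattani--Deligne--Kaplan instead. This controls only the pure part of the
cohomology. We handle logarithmic poles by Proposition \ref{real}, which
rests on o-minimality and an Ax--Schanuel theorem; it is similar in spirit
to the treatment of torsion points on additive extensions in \cite{CMZ}.
For part (ii), we attach to a pencil of forms a Picard--Fuchs operator
which is unchanged by finite covers, and show that the pencil cannot move
while the operator stays fixed. The last step is a case of the negativity
of kernels of Kodaira--Spencer maps (cf.~\cite{Z}). The arguments give no
effective bounds and are confined to characteristic zero.

Section \ref{prel} contains the tools. Theorem \ref{main} is proved in
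Section \ref{fin}: we treat mixed Hodge structures in \ref{sub-real},
bounded degree in \ref{sub-bounded}, and arbitrary degree in
\ref{sub-any}. The corollaries are deduced in Section \ref{app}.

The ground field is $\C$. Varieties are irreducible, and boundaries are
$\mathbb Q$-divisors. To \emph{shrink} a variety means to replace it by a
dense Zariski open subset.

\section{Preliminaries}\label{prel}

\begin{say}[Logarithmic forms]\label{logforms}
Let $K$ be a function field of dimension $n$, and let
$\omega\in(\Omega^n_{K/\C})^{\otimes m}$ be an $m$-canonical form. For a
divisorial valuation $v=c\ord_E$ of $K$, with $c\in\mathbb Q_{>0}$, put
$$
A_\omega(v)=c\Bigl(1+\frac{\ord_E\omega}{m}\Bigr).
$$
We call $\omega$ \emph{logarithmic} if $A_\omega(v)\geq0$ for every $v$. We
have
$$
A_{g\omega}(v)=A_\omega(v)+\frac{v(g)}m,\qquad A_{\omega^k}=A_\omega,\qquad
A_{\omega+\omega'}\geq\min(A_\omega,A_{\omega'}).
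$$
If $v'$ is a divisorial valuation of a finite extension of $K$, then
$A_\omega(v')=A_\omega(v'|_K)$ by the ramification formula. Thus being
logarithmic can be tested after any finite extension.

Let $A_{X,\Delta}$ denote the log discrepancy. For $\omega\in
R_m(X,\Delta)$ we have $A_\omega\geq A_{X,\Delta}$, so $\omega$ is
logarithmic if $(X,\Delta)$ is sub log canonical. A \emph{log smooth pair}
$(X,D)$ will mean a smooth projective variety with a reduced simple normal
crossing divisor. For such a pair, $R_m(X,D)$ consists of the logarithmic
forms which are regular on $X\setminus D$. Hence every finite-dimensional
space of logarithmic forms lies in some $R_m(X,D)$. It follows that
products of logarithmic forms are logarithmic, and so are exterior products
$\omega\boxtimes\omega'$ on products of varieties.
\end{say}

If $A_\eta(\ord_E)=0$, then $\eta$ has a residue $\res_E\eta$, which is a
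nonzero $m$-canonical form on $\C(E)$. If $E'$ lies over $E$ in a finite
extension, with ramification index $k$, then
$\res_{E'}\eta=k^m\res_E\eta$.

\begin{lem}\label{residue}
Let $\eta$ be a logarithmic form. Its residues are logarithmic, and the
pairs $(\C(E),\res_E\eta)$ with $A_\eta(\ord_E)=0$ fall into finitely many
isomorphism classes.
\end{lem}

\begin{proof}
Take $(Y,B)$ log smooth with $\eta\in R_m(Y,B)$. Then
$A_{Y,B}(\ord_E)=0$. So the center of $E$ is a stratum
$Z=\{y_1=\dots=y_c=0\}$ of $B$, and $\ord_E$ is monomial in the local
equations $y_j$ of $B$. After a monomial substitution in
$\GL_c(\mathbb Z)$, the weights are $(1,0,\dots,0)$. Then
$\C(E)=\C(Z)(y_2,\dots,y_c)$ and
$$
\res_E\eta=\pm\eta_Z\boxtimes(d\log y_2\wedge\dots\wedge d\log y_c)^m,
$$
where $\eta_Z$ is the iterated residue along $Z$. The form $\eta_Z$ is
logarithmic by adjunction, and there are finitely many strata.
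\end{proof}

\begin{lem}\label{derivative}
Let $(X,D)$ be log smooth, and let $s\mapsto\omega_s$ be a morphism from a
variety $S$ to $R_m(X,D)\setminus\{0\}$. After shrinking $S$, the following
holds for all $s\in S$ and $\xi\in T_sS$. The rational function
$\psi=\xi(\omega)/\omega_s$ satisfies
$$
v(\psi)\geq-A_{X,D}(v)
$$
for every divisorial valuation $v$ of $\C(X)$.
\end{lem}

\begin{proof}
Take a log resolution $\mathcal X\to X\times S$ of $D\times S$ and the zero
divisor of $\omega$. Let $\mathcal D$ be the union of their preimages and
the exceptional divisor. We shrink $S$ so that it is smooth,
$(\mathcal X,\mathcal D)$ is log smooth over $S$, and every
$\mathcal X_s\to X$ is birational.

Let $e$ generate $\mathcal O_X(K_X+D)$ on an open set, and write
$\omega=ge^m$. Over this open set, $d\log g\wedge e$ is a section of
$\Omega^{n+1}_{\mathcal X}(\log\mathcal D)$. The natural map
$$
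\Omega^{n+1}_{\mathcal X}(\log\mathcal D)\to
\Omega^1_S\otimes\Omega^n_{\mathcal X/S}(\log\mathcal D)
$$
sends it to $d_S\log g\otimes e$. Restricting to $\mathcal X_s$ and
contracting with $\xi$, we see that $\psi e$ has logarithmic poles along
$\mathcal D_s$. This is the required inequality for the valuations centered
in the open set.
\end{proof}

\begin{say}[Good families]\label{good}
A \emph{good family} $\mathcal Z\to S$ over a smooth quasi-projective
variety is the complement of a relative simple normal crossing divisor in a
smooth projective family of pure relative dimension $n$. The fibers may be
disconnected. The groups $H^n(\mathcal Z_s,\mathbb Z)$ modulo torsion form
an admissible graded-polarizable variation of mixed Hodge structure
$\mathbb H$, whose Gauss--Manin connection $\nabla$ has regular
singularities (\cite{SZ}, \cite{PS}). The \emph{periods} of a section are
its coordinates in a flat frame.

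Let $H^n(\mathcal Z_s,\C)=\bigoplus I^{p,q}$ be Deligne's splitting. It is
functorial and compatible with tensor operations, and $I^{p,q}=0$ unless
$p,q\leq n\leq p+q$. By \cite[3.2.13]{D}, taking cohomology classes
identifies the logarithmic $n$-forms regular on $\mathcal Z_s$ with
$F^n=\bigoplus_qI^{n,q}$. The subspace $I^{n,0}=F^n\cap W_n$ corresponds to
the forms holomorphic on a smooth compactification. We also have
\begin{equation}\label{conjF}
\overline{F^1}=\bigoplus_{(p,q)\ne(n,0)}I^{p,q}.
\end{equation}
Indeed, the inclusion $\subset$ follows from $\overline{I^{p,q}}\subset
I^{q,p}\oplus\bigoplus_{a<q,\,b<p}I^{a,b}$, and both sides have the same
codimension.
\end{say}

\begin{say}[Cyclic covers]\label{cyclic}
Let $s\mapsto\omega_s\in R_N(X,D)\setminus\{0\}$ be a morphism on $S$.
Choose an affine open set $X_0\subset X\setminus D$ with a nowhere
vanishing $n$-form $e$, and write $\omega=ge^N$. Put
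$$
\mathcal Z=\{y^N=g\}\subset X_0\times S\times\mathbb G_m,\qquad\sigma=ye.
$$
After shrinking $S$, this is a good family. Since $\sigma^N=\omega$, the
form $\sigma$ is an algebraic section of $F^n$. As $\mathcal Z$ is \'etale
over $X_0\times S$, the connection is computed by differentiating the
coefficient of $e$. In particular,
$$
\nabla_\xi\sigma=\frac1N\,\frac{\xi(\omega)}{\omega}\,\sigma.
$$
\end{say}

\begin{lem}\label{growth}
Let $\mathcal Z\to S\subset\mathbb P^1$ be a good family, let $z$ be a
coordinate on $\mathbb P^1$, and let $\beta$ be a regular relative
$n$-form. Put $A=A_{\beta\wedge d\log z}$.
\begin{itemize}
\item[(i)] If $A(v)\geq0$ for all $v$ trivial on $\C(z)$, then $\beta$ is a
section of $F^n$.
\item[(ii)] Suppose also that $A(v)\geq a\,v(z)$ whenever $v(z)>0$, where
$a\in\mathbb Q$. Then, for every $\varepsilon>0$, the periods of $\beta$
are $O(|z|^{a-\varepsilon})$ on sectors at $z=0$.
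\end{itemize}
\end{lem}

\begin{proof}
In (i), $\beta$ has at most simple poles along the relative boundary. For
(ii), take a root of $z$ such that $z^a$ becomes a rational function and
the family, with its boundary, has semistable reduction at $z=0$. Near the
central fiber, $z^{-a}\beta$ is then a relative logarithmic $n$-form. Its
class lies in the canonical extension with nilpotent residue
(\cite[Section 5]{SZ}). So its periods are bounded by a power of
$|\log z|$.
\end{proof}

\begin{say}[Monodromy groups]\label{monod}
Let $\mathbb E$ be an admissible graded-polarizable integral variation of
mixed Hodge structure on a smooth quasi-projective variety $S$. We
trivialize it on a small ball and call its complex fiber $E$. Let
$G\subset\GL(E)$ be the identity component of the Zariski closure of the
monodromy group, and let $\mathfrak g$ be its Lie algebra. For $s$ in the
ball, let $\mu_s(\lambda)\in\GL(E)$ act by $\lambda^p$ on $I_s^{p,q}$.
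\end{say}

The first two parts of the next lemma are standard (cf.~\cite{A}).

\begin{lem}\label{fixed}
In the setting of \emph{\ref{monod}}, the following hold.
\begin{itemize}
\item[(i)] $\mu_s(\lambda)$ normalizes $G$, and
$\mu_s(\lambda)^{-1}\mu_{s'}(\lambda)\in G$ for all $s,s'$.
\item[(ii)] The Hodge filtrations $F_s$ lie in a single $G$-orbit.
\item[(iii)] Suppose that $F^{n+1}=0$, and let $\tau$ be a holomorphic
section of $F^n$ on $S$. Then the span $E_\tau\subset E$ of its values on
the ball is stable under every $\mu_s(\lambda)$.
\end{itemize}
\end{lem}

\begin{proof}
After a finite \'etale cover, the monodromy lies in $G$. By Chevalley's
theorem, $G$ is the stabilizer of a line in a tensor construction on $E$.
This line embeds in a weight-graded piece, so it has finite monodromy by
\cite[4.2.8]{D}, and $G$ fixes it pointwise. Hence $G$ is the pointwise
stabilizer of the space $I$ of invariants in that tensor construction. By
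the theorem of the fixed part (\cite[4.19]{SZ}, \cite{A}), $I$ is a
constant mixed Hodge substructure. Thus $\mu_s(\lambda)$ preserves $I$, and
its action on $I$ does not depend on $s$. This proves (i).

By (i), the $\mu_{s'}$ form a continuous family of cocharacters of the
algebraic group $G\cdot\mu_s(\C^*)$. By the rigidity of tori they are
conjugate to $\mu_s$ in this group, hence under $G$. This proves (ii).

By analytic continuation, $E_\tau$ is stable under monodromy, hence under
$G$. So $\mu_s(\lambda)E_\tau=\mu_{s'}(\lambda)E_\tau$ contains
$\lambda^n\tau(s')$ for every $s'$. It therefore contains $E_\tau$, and
(iii) follows.
\end{proof}

We need two deep results.

\begin{thm}[{\cite[Theorem 1.1]{CDK}}]\label{cdk}
Consider a polarized integral variation of Hodge structure of weight zero
on a smooth variety $S$, and fix $c>0$. The pairs $(s,\phi)$, where $\phi$
is an integral class of type $(0,0)$ at $s$ of Hodge norm at most $c$, form
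an algebraic set which is finite over $S$.
\end{thm}

In the setting of \ref{monod}, let $\mathcal P\to S$ be the algebraic
bundle of isomorphisms from the de Rham fibers of $\mathbb E$ to $E$. The
flat trivialization defines a local horizontal leaf
$\mathcal L\subset\mathcal P$. Since the connection is regular,
$\mathcal L$ lies in a smooth algebraic subset $\Omega\subset\mathcal P$,
the period torsor, with $T_x\Omega=T_x\mathcal L\oplus\mathfrak g$ for
$x\in\mathcal L$.

\begin{thm}[{Ax--Schanuel theorem, \cite{BT}; see also \cite{BCFN}}]
\label{ax}
Let $C\subset\mathcal L$ be a connected locally closed complex submanifold
whose image in $S$ is Zariski dense. Then the Zariski closure of $C$ in
$\Omega$ has dimension at least $\dim C+\dim G$.
\end{thm}

We will use it in infinitesimal form.

\begin{lem}\label{ax-inf}
Let $C\subset\mathcal L$ be a holomorphic disc whose image in $S$ is
Zariski dense. Let $\epsilon$ be an algebraic section of a vector bundle on
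$\Omega$ which vanishes on $C$. Then
$d\epsilon_x(\mathfrak g)\subset d\epsilon_x(T_x\mathcal L)$ for all
$x\in C$ outside a discrete set.
\end{lem}

\begin{proof}
Let $\Omega'$ be the Zariski closure of $C$. The horizontal distribution is
algebraic and integrable. On a smooth dense open subset of $\Omega'$, it
meets $T\Omega'$ in an integrable subbundle, say of rank $k$. Let $x\in C$
lie in this open set. The local integral manifold through $x$ lies in
$\mathcal L$ and contains the germ of $C$. Applying Theorem \ref{ax} to it
gives $\dim\Omega'\geq k+\dim G$. Hence
$T_x\Omega'+T_x\mathcal L=T_x\Omega$. The lemma follows because
$d\epsilon_x$ vanishes on $T_x\Omega'$.
\end{proof}

\section{Finiteness theorems for correspondences}\label{fin}

We first prove a statement on mixed Hodge structures, and then the two
parts of Theorem \ref{main}. The proofs of the two parts are independent.

\subsection{Forms with no holomorphic component}\label{sub-real}

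We denote the $I^{n,0}$-component of a class $\tau$ by $\tau^{n,0}$.

\begin{prop}\label{real}
Let $\mathcal Z\to S$ be a good family, and let $\tau$ be an algebraic
section of $F^n$. Assume that, for every $s\in S$, the map
$\xi\mapsto\nabla_\xi\tau$ embeds $T_sS$ into $I_s^{n,0}$. Then
$\tau(s)^{n,0}=0$ for only finitely many $s$.
\end{prop}

\begin{proof}
By \eqref{conjF}, the set in question is
$\{s\mid\tau(s)\in\overline{F^1_s}\}$. Choose a simple normal crossing
compactification of $S$. On products of sectors near the boundary, periods
are polynomials in rational powers and logarithms of the coordinates, with
meromorphic coefficients. So the set is definable in the o-minimal
structure $\mathbb R_{\mathrm{an},\exp}$. Suppose that it is infinite. By
analytic cell decomposition (\cite{DM}), it contains a real analytic arc
$\gamma$.

\smallskip
\noindent\emph{Step 1. Complexification.}
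Let $\overline S$ be the complex conjugate variety, which has the same
points as $S$. The conjugate family gives a variation $\mathbb H'$ on
$\overline S$ with the same local system as $\mathbb H$ and with Hodge
filtration $F'=\overline F$. The class $\overline\tau$ is an algebraic
section of $F'^n$.

We embed $\gamma$ diagonally in $S\times\overline S$. Its Zariski closure
is irreducible; let $M$ be the smooth locus of this closure. After
shortening $\gamma$, it lies in $M$ and has a complexification
$C\subset M$, which is a Zariski dense holomorphic disc. We apply
\ref{monod} to
$$
\mathbb E=\mathrm{pr}_1^*\mathbb H\oplus\mathrm{pr}_2^*\mathbb H'
$$
on $M$. We use the same flat trivialization for both summands, so that
$E=H\oplus H$ and $\mathfrak g\subset\mathfrak{gl}(H)\oplus\mathfrak{gl}(H)$.
The antiholomorphic involution $(s,t)\mapsto(t,s)$ fixes $\gamma$ pointwise
and respects the Zariski topology. So it preserves $M$, and it exchanges
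the two local systems. Therefore $\mathfrak g$ is stable under
$\iota(\zeta_1,\zeta_2)=(\zeta_2,\zeta_1)$.

A point of $\Omega$ over $(s,t)$ is a pair $(\Pi_1,\Pi_2)$ of isomorphisms
from the two de Rham fibers to $H$. Put
$$
\epsilon=\bigl(\Pi_1\tau(s)\bmod\Pi_2F'^1_t,\ \
\Pi_2\overline\tau(t)\bmod\Pi_1F^1_s\bigr).
$$
This is an algebraic section of a vector bundle on $\Omega$. On
$\mathcal L$ it vanishes over $\gamma$, hence over $C$. We identify
$\mathcal L$ with an open subset of $M$. By Lemma \ref{ax-inf}, there is a
point $x\in\gamma$ at which
\begin{equation}\label{transversal}
d\epsilon(\mathfrak g)\subset d\epsilon(T_xM).
\end{equation}

\smallskip
\noindent\emph{Step 2. The differential at $x$.}
The target of $d\epsilon$ is
$$
H/\overline{F^1}\oplus H/F^1=E/\overline{F^1E}\simeq I^{n,0}(E).
$$
We write $[\ \cdot\ ]$ for the projection onto it. Put
$\Sigma=(\tau,\overline\tau)$, put $a(\zeta)=[\zeta\Sigma]$ for
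$\zeta\in\mathfrak g$, and let $J=a(\mathfrak g)$. For
$\zeta=(\zeta_1,\zeta_2)\in\mathfrak g$, we have
$$
d\epsilon(\zeta)=
\bigl[\bigl((\zeta_1-\zeta_2)\tau,(\zeta_2-\zeta_1)\overline\tau\bigr)\bigr]
=a(\zeta)-a(\iota\zeta).
$$
By Lemma \ref{fixed} (i), $\mu_x$ grades $\mathfrak g$. Since
$\Sigma\in F^nE$, the value $a(\zeta)$ depends only on the component of
$\zeta$ of degree zero. If $\zeta$ has degree zero, then $\zeta_1$
preserves $F^1$, which contains $\overline\tau$, and $\zeta_2$ preserves
$\overline{F^1}$, which contains $\tau$. In that case $a(\iota\zeta)=0$.
Hence $J\subset d\epsilon(\mathfrak g)$.

Let $\xi\in T_xM$. By Lemma \ref{fixed} (ii), the derivative of the Hodge
filtration along $\xi$ is induced by some $\zeta_\xi\in\mathfrak g$. Since
$\iota\mathfrak g=\mathfrak g$, we get
$$
d\epsilon(\xi)=[\nabla_\xi\Sigma]-a(\iota\zeta_\xi)
\equiv[\nabla_\xi\Sigma]\pmod J.
$$
Put $B=\{\xi\in T_xM\mid d\epsilon(\xi)\in J\}$. By assumption,
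$\xi\mapsto[\nabla_\xi\Sigma]$ is injective. It maps $B$ into $J$, so
$\dim B\leq\dim J$. On the other hand, $d\epsilon(B)=J$ by
\eqref{transversal}. Thus $d\epsilon$ is injective on $B$. But the line
$T_xC$ is killed by $d\epsilon$, and in particular lies in $B$. This is a
contradiction.
\end{proof}

\subsection{Correspondences of bounded degree}\label{sub-bounded}

\begin{defn}
Let $\omega$ and $\eta$ be $m$-canonical forms on function fields $K$ and
$L$ of dimension $n$. We write $\omega\sim_d\eta$ if there are
$\C$-embeddings $K\to K'\leftarrow L$ of degree at most $d$ under which
$\omega$ and $\eta$ have the same image.
\end{defn}

\begin{thm}\label{bounded}
Let $\eta$ be a logarithmic $m$-canonical form on $L$, and let $V$ be a
finite-dimensional space of $m$-canonical forms on $K$. Then
$\{\omega\in V\mid\omega\sim_d\eta\}$ is finite for every $d$.
\end{thm}

\begin{proof}
We use induction on $n$. The cases $n=0$ and $\eta=0$ are trivial. We call
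$\omega$ \emph{special} if $\omega\sim_d\eta$. Special forms are
logarithmic, so we may assume that $V=R_m(X,D)$ with $(X,D)$ log smooth.
Suppose that there are infinitely many. Then there is a locally closed
subvariety $S\subset V\setminus\{0\}$ of positive dimension in which the
special points are Zariski dense. We shrink $S$ as in Lemma
\ref{derivative} and \ref{cyclic}. This gives a good family
$\mathcal Z\to S$ and a section $\sigma$ with $\sigma^m=\omega$.

\smallskip
\noindent\emph{Step 1. The restriction $\omega|_D$ is constant on $S$.}
Let $D_i$ be a component of $D$, and let $\omega$ be special with
$\omega|_{D_i}\ne0$. Choose a divisor $E'$ of $K'$ over $D_i$, and let $E$
be the divisor of $L$ below $E'$. Then $A_\eta(\ord_E)=0$. The
ramification indices $k_1,k_2$ and the residue degrees of $E'$ over $D_i$
and over $E$ are at most $d$. Hence
$$
\res_{D_i}\omega\sim_d(k_2/k_1)^m\res_E\eta.
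$$
By Lemma \ref{residue}, the right-hand side belongs to a finite list of
logarithmic forms. By induction, $\omega|_{D_i}$ takes finitely many values
at the special points. It is therefore constant on $S$.

\smallskip
\noindent\emph{Step 2. The map $\xi\mapsto\nabla_\xi\sigma$ embeds $T_sS$
into $I_s^{n,0}$.}
Let $\xi\neq0$ and $\psi=\xi(\omega)/\omega_s$. Then $\nabla_\xi\sigma$ is
the class of the nonzero form $\psi\sigma/m$. It suffices to show that
$A_{\psi\sigma}(v)>0$ for every $v$. Write $\omega=ge^m$, where $e$
generates $\mathcal O_X(K_X+D)$ at the center of $v$. Then
$$
A_{\psi\sigma}(v)=A_{X,D}(v)+\frac{v(g_s)}m+v(\psi).
$$
If $v(g_s)>0$, this is positive by Lemma \ref{derivative}. If $v(g_s)=0$,
it is the sum of the nonnegative numbers $A_{X,D}(v)$ and $v(\xi(g))$. The
first is positive if the center of $v$ is not contained in $D$. Otherwise
the second is positive, by Step 1.

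\smallskip
\noindent\emph{Step 3. The holomorphic component.}
For a smooth projective $n$-fold $Z$, possibly disconnected, let
$\mathrm T(Z)\subset H^n(Z,\mathbb Q)$ be the smallest Hodge substructure
whose complexification contains $H^{n,0}$. Cup product with an ample class
kills $H^{n,0}$, hence $\mathrm T(Z)$. So $\mathrm T(Z)$ is primitive, and
the intersection form defines a Hodge norm on it. By minimality, pull-back
and push-forward under generically finite maps respect these substructures.
If the map has degree $k$ over every component, then pull-back multiplies
norms by $\sqrt k$, and its adjoint, push-forward, has norm at most
$\sqrt k$.

Let $\widetilde X_s$ be the fiber of the smooth compactification of
$\mathcal Z\to S$. Let $\widetilde Y$ be a smooth projective model of the
full cyclic cover defined by $\eta$, with tautological root $\sigma_Y$. Put
$\beta_Y=\sigma_Y^{n,0}$. This holomorphic form does not depend on the open
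set used to compute it. For special $s$, the cyclic cover of $K'$ has a
smooth projective model with morphisms $p$ to $\widetilde X_s$ and $q$ to
$\widetilde Y$. They have constant degrees at most $d$, and
$p^*\sigma(s)=q^*\sigma_Y$. By functoriality of Deligne's splitting,
$p^*\sigma(s)^{n,0}=q^*\beta_Y$. Therefore
\begin{equation}\label{pure}
\sigma(s)^{n,0}=\frac{\phi_s(\beta_Y)}{\deg p},\qquad
\phi_s=p_*q^*\colon\mathrm T(\widetilde Y)\to
H^n_{\mathrm{prim}}(\widetilde X_s,\mathbb Q).
\end{equation}
Here $\phi_s$ is a morphism of Hodge structures which respects the integral
lattices and has operator norm at most $d$.

We apply Theorem \ref{cdk} to the variation
$\operatorname{Hom}(\mathrm T(\widetilde Y),
H^n_{\mathrm{prim}}(\widetilde X_s))$. The pairs $(s,\phi_s)$ lie in a
locus of Hodge classes which is finite over $S$. After shrinking $S$, this
locus, with its reduced structure, is finite \'etale over $S$. One of its
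components $S_1$ contains a Zariski dense set of pairs $(s,\phi_s)$ with
the same value $k$ of $\deg p$. On $S_1$, the tautological Hodge class
$\phi$ is flat. So $\beta=\phi(\beta_Y)/k$ is a flat section of $I^{n,0}$.
It is algebraic because the connection is regular.

Put $\tau=\sigma-\beta$ on $S_1$. By Step 2, it satisfies the assumption of
Proposition \ref{real}. By \eqref{pure}, $\tau^{n,0}$ vanishes on a Zariski
dense set. This contradicts $\dim S_1>0$.
\end{proof}

\subsection{Correspondences of arbitrary degree}\label{sub-any}

Without a bound on the degree, the classes $\phi_s$ are unbounded. We
replace them by a differential operator.

\begin{thm}\label{pencil}
Let $\eta_0,\eta_1$ be linearly independent logarithmic $m$-canonical forms
on $L$, and let $V$ be a finite-dimensional space of $m$-canonical forms on
$K$. Call $(\omega_0,\omega_1)\in V^2$ special if it becomes equal to
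$(\eta_0,\eta_1)$ in some common finite extension of $K$ and $L$. Then the
special pairs have only finitely many ratios $\omega_1/\omega_0\in K$.
\end{thm}

\begin{proof}
As before, we may assume that $V=R_m(X,D)$ with $(X,D)$ log smooth. Let $S$
be an irreducible component of the Zariski closure of the special pairs. It
suffices to show that $u=\omega_1/\omega_0$ does not depend on the point of
$S$. We may shrink $S$, so we assume that $\omega_0,\omega_1$ are
everywhere linearly independent and that Lemma \ref{derivative} applies to
both. The special points are dense. Hence it is enough to prove that
$\xi(u)=0$ for every special $s$ and every $\xi\in T_sS$.

\smallskip
\noindent\emph{Step 1. The Picard--Fuchs operator.}
Let $w$ be a new variable and put $N=2m$. We apply \ref{cyclic} to
$$
\sigma^N=\omega_0(\omega_1-w\omega_0)=(u-w)\,\omega_0^2.
$$
This gives a good family $\mathcal Z\to S^+$ over a dense open set
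$S^+\subset S\times\mathbb A^1$. Let $P\in\C(S)(w)[\partial_w]$ be the
monic operator of least order $r$ which kills the class of $\sigma$. We
shrink $S^+$ so that $P$ has regular coefficients and
$\sigma,\nabla_w\sigma,\dots,\nabla_w^{r-1}\sigma$ are independent at every
point. We also shrink $S$ so that $S^+\to S$ is surjective.

For one pair $(\omega_0,\omega_1)$ on $K$, let $\widetilde K$ be the cyclic
extension of $K(w)$ on which $\sigma$ is defined. Put
$$
\mathcal M(K)=\Omega^n_{\widetilde K/\C(w)}\big/\,
d\Omega^{n-1}_{\widetilde K/\C(w)}.
$$
This $\C(w)[\partial_w]$-module is the direct limit of the $n$-th de Rham
cohomology groups of the dense open subsets of the generic fiber. For a
finite extension $K'$ of $K$, the map $\mathcal M(K)\to\mathcal M(K')$ is
injective, because the trace commutes with $d$. So the minimal monic
operator killing $\sigma$ in $\mathcal M(K)$ is unchanged by finite
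extensions. At every special point, it is therefore the operator
$Q\in\C(w)[\partial_w]$ attached to $(\eta_0,\eta_1)$.

It follows that $P_s$ is right divisible by $Q$ for all special $s$. By
density, the remainder of $P$ on division by $Q$ is zero, say $P=P'Q$. From
now on we fix a special $s$ and $\xi\in T_sS$, and put
$\rho=\nabla_\xi\sigma$. We differentiate $P\sigma=0$ along $\xi$. As $Q$
does not depend on $s$, we get
$$
P_s\rho=-\xi(P')\,Q\sigma=0\quad\text{in }\mathcal M(K).
$$
Hence there are a curve $S'=\C\setminus\{b_1,\dots,b_k\}$ in the fiber of
$S^+$ over $s$ and a dense open subfamily
$\mathcal Z'\subset\mathcal Z|_{S'}$, good over $S'$, in whose cohomology
$P_s\rho=0$. Let $\mathbb H$ and $\mathbb H'$ be the variations on $S'$
given by $\mathcal Z$ and $\mathcal Z'$.

\smallskip
\noindent\emph{Step 2. Logarithmic estimates.}
Put $\psi_j=\xi(\omega_j)/\omega_j$ and $\delta=\psi_1-\psi_0=\xi(u)/u$. By
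Lemma \ref{derivative}, the forms $\psi_0^m\omega_j$ and $\delta^m\omega_j$
are logarithmic. By \ref{cyclic},
\begin{equation}\label{kappa}
N\rho=2\psi_0\sigma+\kappa,\qquad\text{where }
\kappa=\frac{\xi(u)}{u-w}\,\sigma.
\end{equation}
We have to show that $\kappa=0$.

Let $\psi\in\{1,\psi_0\}$ and $b\in\C\cup\{u\}$. The $N$-th power of
$\psi\sigma\wedge d\log(w-b)$ is
$$
(\psi^N\omega_0\omega_1)\boxtimes(d\log(w-b))^N
-w\,(\psi^N\omega_0^2)\boxtimes(d\log(w-b))^N.
$$
Both exterior products are logarithmic on $K(w-b)=K(w)$. So this form has
$A(v)\geq0$ whenever $v(w)\geq0$. Note that
$\nabla_w(\psi\sigma)=\psi\sigma/(N(w-u))$. Lemma \ref{growth} now gives
the following, in both $\mathbb H$ and $\mathbb H'$.
\begin{itemize}
\item[(a)] $\psi\sigma$ and $\nabla_w(\psi\sigma)$ are sections of $F^n$.
The periods of $\psi\sigma$ are $O(|w-b|^{-\varepsilon})$ near every
$b\in\C$.
\end{itemize}
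Next put $t=w/u$. A direct computation gives
$$
w\,(\kappa\wedge d\log w)^N
=(\delta^m\omega_1)^2\boxtimes t(1-t)^{1-N}(d\log t)^N.
$$
The last factor has poles of orders $N-1$, $N-1$ and $2$ at $t=0,1,\infty$.
Since $N\geq2$, the right-hand side is logarithmic on $K(t)=K(w)$. We apply
Lemma \ref{growth} with $z=1/w$ and $a=1/N$.
\begin{itemize}
\item[(b)] $\kappa$ is a section of $F^n$, and its periods are
$O(|w|^{-1/N+\varepsilon})$ near $\infty$.
\end{itemize}
In particular, $\rho$ is a section of $F^n$ by \eqref{kappa}.

\smallskip
\noindent\emph{Step 3. The derivative of $\kappa$.}
Consider the section $(\sigma,\rho)$ of $\mathbb H\oplus\mathbb H'$. In a
local flat trivialization, let $E_0\subset H\oplus H'$ be the span of its
values. The section is killed by $P_s$, so $\dim E_0\leq r$. The projection
of $E_0$ to $H$ has dimension $r$. Therefore
$$
E_0\cap(0\oplus H')=0.
$$
This has two consequences. First, the periods of $\rho$ are linear
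combinations of the periods of $\sigma$. Second, by Lemma \ref{fixed}
(iii), the homogeneous components of $(\nabla_w\sigma,\nabla_w\rho)\in E_0$
for $\mu_w$ again lie in $E_0$. Those of degree $p<n$ lie in $0\oplus H'$
by (a), so they vanish. Thus $\nabla_w\rho\in F^n$. By (a) and
\eqref{kappa}, we obtain the following in $\mathbb H'$.
\begin{itemize}
\item[(c)] $\nabla_w\kappa$ is a section of $F^n$, and the periods of
$\kappa$ are $O(|w-b|^{-\varepsilon})$ near every $b\in\C$.
\end{itemize}

\smallskip
\noindent\emph{Step 4. The maximum principle.}
Suppose that $\kappa\ne0$. As $\kappa$ is logarithmic, its class in
$\mathbb H'$ is nonzero. Take the least $j$ with $\kappa\in W_j$, and let
$\nu\neq0$ be the image of $\kappa$ in $\operatorname{Gr}^W_j\mathbb H'$.
The polarization gives a flat Hermitian form $h$ which is positive definite
on $F^n\operatorname{Gr}^W_j$. Both $\nu$ and $\nu'=\nabla_w\nu$ lie in
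this subbundle. Hence, where $\nu\neq0$, the Cauchy--Schwarz inequality
gives
$$
\partial_w\partial_{\overline w}\log h(\nu,\nu)
=\frac{h(\nu',\nu')h(\nu,\nu)-|h(\nu',\nu)|^2}{h(\nu,\nu)^2}\geq0.
$$
Choose $c>0$ with $kc<2/N$. The function
$$
\log h(\nu,\nu)+c\sum_{i=1}^k\log|w-b_i|
$$
is subharmonic on $S'$ and is not identically $-\infty$. Since $h$ is flat,
(b) and (c) show that it tends to $-\infty$ at each $b_i$ and at $\infty$.
This contradicts the maximum principle. Thus $\kappa=0$, that is,
$\xi(u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $R_m(Y,\Gamma)\neq0$. Let $\eta_0,\dots,\eta_r$ be a
basis. These forms are logarithmic by \ref{logforms}. If
$\ell\in\mathcal C_d$, then $\ell(\eta_j)\sim_d\eta_j$ for every $j$, so
(i) follows from Theorem \ref{bounded}. By Theorem \ref{pencil}, each ratio
$\ell(\eta_j)/\ell(\eta_0)$ takes finitely many values on
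$\bigcup_d\mathcal C_d$. Two maps with the same ratios differ by a rational
function. This proves (ii).
\end{proof}

\section{Applications and examples}\label{app}

\begin{proof}[Proof of Corollary \ref{cor-group}]
Take $(Y,\Gamma)=(X,\Delta)$, and assume that $R_m(X,\Delta)\neq0$. A
birational map preserving this space acts by an element of $\mathcal C_1$,
which is finite. Every member of $\bigcup_d\mathcal C_d$ is injective,
hence bijective. If $\ell=\varphi\,\ell_j$, then multiplication by
$\varphi$ preserves $R_m(X,\Delta)$. It has an eigenvector, so $\varphi$ is
constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ram}]
Write $U=X\setminus D$ with $(X,D)$ log smooth. Choose a nonzero
logarithmic $m$-canonical form $\eta$ which is regular on $U'$. For each
map $f$ in the statement, $f^*\eta$ is logarithmic. It is regular on $U$,
because $f$ is a morphism outside a set of codimension two. So
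$f^*\eta\in R_m(X,D)$, and by Theorem \ref{bounded} it has finitely many
possible values. The ramification divisor $R_f$ satisfies
$0\leq mR_f\leq\operatorname{div}(f^*\eta)$ on $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ko}]
Let $n=\dim U$ and $k=n-\dim Y$. After shrinking $U$, we may assume that
$U=X\setminus D$ with $(X,D)$ log smooth, and that $U$ carries
algebraically independent invertible functions $x_1,\dots,x_n$. For each
$f$, we can choose $k$ of these functions which, together with $f$, give a
dominant generically finite map $U\dashrightarrow Y\times\mathbb G_m^k$.
Let $\eta_0,\dots,\eta_r$ be a basis of $R_m(Y,\Gamma)$. The forms
$$
\eta_j\boxtimes(d\log t_1\wedge\dots\wedge d\log t_k)^m
$$
on $Y\times\mathbb G_m^k$ are logarithmic. Their pull-backs are regular on
$U$, so they lie in $R_m(X,D)$. By Theorem \ref{pencil}, each function
$f^*(\eta_j/\eta_0)$ has finitely many possible values. These functions
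determine $\Phi_m\circ f$.
\end{proof}

Finally, we check that the restrictions in Theorem \ref{main} are
necessary.

\begin{ex}\label{sharp}
In all three examples $m=1$.

(1) Let both pairs be $(\mathbb P^1,3[\infty])$, which is not log
canonical. Then $R_1$ has the basis $dx,\,x\,dx$, on which
$x\mapsto\lambda x$ acts by $\operatorname{diag}(\lambda,\lambda^2)$. Both
(i) and (ii) fail.

(2) Let both pairs be $(\mathbb P^1,[0]+[\infty])$. The graph of
$x\mapsto x^k$ multiplies $d\log x$ by $k$, and its transpose multiplies it
by $1/k$. So in (i) it is not enough to bound only one of $\deg p$ and
$\deg q$.

(3) Let $Y$ be an elliptic curve, let $X\subset Y\times Y$ be a smooth
ample curve, and let $\Delta=\Gamma=0$. Under the projections
$\pi_1,\pi_2$, a nonzero holomorphic form on $Y$ pulls back to linearly
independent forms $\alpha_1,\alpha_2$ on $X$. Under $\pi_1+k\pi_2$ it pulls
back to $\alpha_1+k\alpha_2$. These forms are pairwise non-proportional, so
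the function $\varphi$ in (ii) cannot be required to be constant.
\end{ex}

\end{document}
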